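\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\mmod}{/\!\!/}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
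\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\title{Cohomology of \texorpdfstring{$p$}{p}-adic groups at non-banal primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a nonarchimedean local field with residue field $\F_q$ of characteristic $p$. We determine the mod $\ell$ Betti numbers of $\GL_n(E)$ and of all its inner forms, for every $n$ and every prime $\ell\neq p$. This extends Quillen's computation from finite fields to local fields. We also determine the Betti numbers of every split reductive group at the odd pretty good primes dividing $q-1$, including those which divide the order of the Weyl group. For $\GL_n$ and for simply connected simple groups, the same formulas hold for the discrete groups $G(\F_q[z,z^{-1}])$.
\end{abstract}

\maketitle

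\tableofcontents

\section{Introduction}

\subsection{Motivation and overview}
Let $G$ be a reductive group over a nonarchimedean local field $E$ with residue field $\F_q$ of characteristic $p$. The continuous cohomology of $G(E)$ with trivial coefficients is the algebra of self-extensions of the trivial smooth representation. In characteristic $0$ it is an exterior algebra on the rational characters of $G$ \cite{Cas74,BW00}. Orlik \cite{Orl05} and Dat \cite{Dat06} extended this to other coefficient rings, under hypotheses which include that the characteristic $\ell$ is \emph{banal}, i.e.\ prime to the pro-order of every compact open subgroup.

At a non-banal prime $\ell\neq p$ the cohomological dimension is infinite and the answer is very different. These primes matter in arithmetic: Venkatesh's derived Hecke operators \cite{Ven19}, for instance, are built from such classes at places where $\ell\mid q-1$. Over the residue field, the cohomology $H^*(\GL_n(\F_q),\F_\ell)$ was computed by Quillen \cite{Qui72} for all $n$ and all $\ell\neq p$. The corresponding problem for $\GL_n(E)$ has, as far as we know, remained open.

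The closest earlier results are the following.
\begin{itemize}
\item In the limit $n\to\infty$ the problem belongs to the $K$-theory of local fields and local division algebras \cite{Sus84,SY86}.
\item Knudson \cite{Knu97} wrote down the spectral sequence of the building for $\SL_n$ over a ring of Laurent polynomials, and used it in low degrees. See \cite{Hut14} for more on $\SL_2$.
\item Aguad\'e--Ruiz \cite{AR13} and Foley \cite{Fol15} made computations for Kac--Moody groups of rank two over $\F_q$, whose buildings are trees. Foley also gave a homology decomposition by finite subgroups in every rank.
\item If $\ell$ divides $q-1$ but not the order of the Weyl group, the cohomology of a parahoric subgroup consists of invariants in the cohomology of a torus. This is the setting of \cite{Ven19}, and in it our formulas follow by averaging.
\end{itemize}

We solve the problem additively for $\GL_n$ and its inner forms, with no restriction on $n$ or on $\ell\neq p$. We then deduce the answer for split groups when $\ell\mid q-1$.

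\subsection{Main results for general linear groups}
Fix a prime $\ell\neq p$ and let $e$ be the order of $q$ in $\F_\ell^\times$. For a group $H$ put $P(H)=\sum_j\dim H^j(H,\F_\ell)\,t^j$. Let $D$ be a central division algebra of dimension $d^2$ over $E$, and put $f=e/\gcd(e,d)$. The case $D=E$ is allowed, and then $f=e$.

\subsubsection{The Poincar\'e series}
\begin{theorem}[Theorem \ref{thm:GL}]
For every prime $\ell\neq p$,
\[
\sum_{m\geq 0}P(\GL_m(D))\,x^m=\frac{1+tx}{1-x}\,\prod_{j\geq 1}\frac{(1+t^{2ej-1}x^f)(1+t^{2ej+1}x^f)}{(1-t^{2ej}x^f)^2}.
\]
\end{theorem}

Thus the Betti numbers depend only on $m$, $e$ and $f$. If $\ell\mid q-1$, then $\GL_m(D)$ has the same Betti numbers as $\GL_m(E)$, whatever $D$ is. We also obtain the exact range of homological stability.

\begin{corollary}[Corollary \ref{cor:stability}]
Let $m\geq 2$. The restriction $H^j(\GL_m(D),\F_\ell)\to H^j(\GL_{m-1}(D),\F_\ell)$ is surjective for all $j$. It first fails to be injective in degree $2ea$ if $m=af+1$, and in degree $2ea-1$ if $m=af$ and $f>1$. For all other $m$ it is an isomorphism in every degree.
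\end{corollary}

\subsubsection{The building as a cyclic bar construction}
The cohomology of $\GL_m(D)$ is glued from that of the stabilizers of cells in the building. Modulo pro-$p$ groups, these are products of general linear groups over the residue field of $D$. If all $m$ are taken together, the gluing data form a twisted cyclic bar construction (Proposition \ref{prop:cyclic}). The second page of the resulting spectral sequence is therefore a twisted Hochschild homology of Quillen's algebra, and is easy to compute.

The main point is that there are no further differentials, even when $\ell\leq m$ or $\ell\mid d$. The second page embeds into its analogue for the $K$-theory space. There we can remove the dependence on $D$ by Galois descent, and exclude the remaining differentials by comparing with $\Fbar$.

\subsection{Main results and methods for split groups}
Let $G$ be split, with maximal split torus $T$, character lattice $X$ and Weyl group $W$. We use Herpel's \emph{pretty good} primes (Definition \ref{def:pg}). All very good primes are pretty good, and so is every prime for $\GL_n$.

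\subsubsection{Primes dividing \texorpdfstring{$q-1$}{q-1}}
\begin{theorem}[Theorem \ref{thm:split}]
Let $\ell$ be an odd prime which divides $q-1$ and is pretty good for $G$. Then
\[
P(G(E))=\frac{1}{|W|}\sum_{w\in W}\frac{\det(1+tw\mid X)^2}{\det(1-t^2w\mid X)}.
\]
\end{theorem}

This covers all odd $\ell\mid q-1$ for the split symplectic and orthogonal groups of any rank, and for example $\ell=7$ for $E_8$. The right-hand side counts $W$-invariants in characteristic $0$. It also occurs as the equivariant Poincar\'e series of commuting pairs in a compact Lie group \cite{Bai07}. Its shape suggests that the cohomology is detected on $T(E)$. This fails as soon as $\ell$ divides $|W|$, although the analogous statement for $G(\F_q)$ is true.

\begin{corollary}[Corollary \ref{cor:detection}]
Under the same hypotheses, $H^*(G(E),\F_\ell)\to H^*(T(E),\F_\ell)$ is injective if and only if $\ell\nmid|W|$.
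\end{corollary}

In place of $T$ we use a Levi subgroup $M$ with $[W:W_M]$ prime to $\ell$ which, up to split torus factors, is a product of general linear groups. A transfer shows that the second page for $G$ is a summand of the second page for $M$, and the result for $\GL_n$ then applies.

\subsubsection{Arithmetic groups}
Foley's work \cite{Fol15} carries both theorems over to a family of $S$-arithmetic groups of unbounded rank (Proposition \ref{prop:laurent}). The first computes $P(\GL_n(\F_q[z,z^{-1}]))$ for all $\ell\neq p$. The second computes $P(G(\F_q[z,z^{-1}]))$ for simply connected simple $G$, under the same hypotheses on $\ell$.

We do not give a presentation of the cohomology rings. For groups other than $\GL_m(D)$, we do not treat primes outside the hypotheses of Theorem \ref{thm:split}.

\subsection{Outline of the sections}
\S2: we collect the results of Quillen that are needed.

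\S3: we set up the spectral sequence of the building, identify it with that of a cyclic bar construction for $\GL_m(D)$, and compare with Laurent polynomials.

\S4: we compute the second page for $\GL_m(D)$ and prove degeneration.

\S5: we treat split groups.

Appendix: we prove two lemmas on root data and finite reductive groups at pretty good primes.

\subsection{Notation and conventions}
\begin{itemize}
\item $\mc O_E$ and $\mc O_D$ are the rings of integers of $E$ and $D$, and $F$ is the $q$-power Frobenius of $\Fbar$.
\item $k=\F_\ell$. Homology and cohomology have coefficients in $k$ unless stated otherwise.
\item The cohomology of a locally profinite group is computed with locally constant cochains. Dividing a profinite group by a closed normal pro-$p$ subgroup does not change it.
\item $k[\,\cdot\,]$, $\ext[\,\cdot\,]$ and $\Gamma[\,\cdot\,]$ denote polynomial, exterior and divided power algebras over $k$. Exterior generators have square zero also when $\ell=2$. Divided powers are written $\gamma_n(y)$.
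\item A product or tensor product over ``$e\mid i$'' runs over the positive multiples $i$ of $e$.
\item Buildings are enlarged buildings, so stabilizers of points are compact open. We use \cite{Tit79} for their standard properties.
\item A spectral sequence \emph{degenerates} if all differentials vanish from the second page on. When the second page is finite dimensional in each total degree, this means that it has the same Poincar\'e series as the abutment.
\end{itemize}

\section{General linear groups over finite fields}
This section contains nothing new, and serves to fix notation.

\subsection{Quillen's algebra}
Let $\kappa=\F_{q^d}$. The order of $q^d$ in $k^\times$ is $f=e/\gcd(e,d)$. Let $\mc V(\kappa)$ be the groupoid with objects the integers $m\geq0$ and with automorphism groups $\GL_m(\kappa)$. Block sum makes it a strictly associative symmetric monoidal groupoid. Its homology
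\[
A(\kappa)=\bigoplus_{m\geq0}H_*(\GL_m(\kappa))
\]
is a graded-commutative algebra, with a second grading by the \emph{rank} $m$.

Let $\epsilon\in H_0(\GL_1(\kappa))$ be the class of a point. Let $C$ be the multiplicative group of the degree $f$ extension of $\kappa$, embedded in $\GL_f(\kappa)$ by a choice of basis. It is cyclic of order divisible by $\ell$, so each $H_j(C)$ is a line. For $f\mid i$, let $\xi_i$ and $\eta_i$ be the images in $A(\kappa)$ of generators of $H_{2i}(C)$ and $H_{2i-1}(C)$. They have rank $f$.

\begin{theorem}[{\cite[Theorem 3]{Qui72}}]\label{thm:quillen}
For every $\ell\neq p$,
\[
A(\kappa)=k[\epsilon]\otimes\bigotimes_{f\mid i}\bigl(k[\xi_i]\otimes\ext[\eta_i]\bigr).
\]
\end{theorem}

\begin{remark}\label{rem:quillen}
If $\ell$ is odd and $f=1$, this says that $A(\kappa)$ is the free graded-commutative algebra on $H_*(\kappa^\times)$. Dually, restriction is an isomorphism $H^*(\GL_n(\kappa))\cong H^*((\kappa^\times)^n)^{S_n}$.
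\end{remark}

\begin{lemma}\label{lem:frob}
Let $h$ be prime to $d$. The automorphism of $A(\kappa)$ induced by $F^h$ fixes $\epsilon$ and multiplies $\xi_i$ and $\eta_i$ by $q^{hi}$. This scalar is $1$ if and only if $e\mid i$.
\end{lemma}

\begin{proof}
The automorphism $F^h$ of the degree $f$ extension is semilinear over $\kappa$. Hence applying $F^h$ to the matrix entries of $C\to\GL_f(\kappa)$ gives, up to conjugation, the same homomorphism as precomposing with the $q^h$-power map of $C$. That map acts on $H_{2i}(C)$ and $H_{2i-1}(C)$ by $q^{hi}$. Since $f\mid i$, the order of $q^i$ in $k^\times$ divides $d$, so it is prime to $h$. Thus $q^{hi}=1$ if and only if $q^i=1$.
\end{proof}

\subsection{\texorpdfstring{$K$}{K}-theory spectra}
Let $\bK(\kappa)$ be the connective $K$-theory spectrum. The space $K(\kappa)=\Omega^\infty\bK(\kappa)$ is the group completion of the classifying space of $\mc V(\kappa)$. Write $\bK^\circ(\kappa)=\tau_{\geq1}\bK(\kappa)$ and $K^\circ(\kappa)=\Omega^\infty\bK^\circ(\kappa)$, and use the same notation for $\Fbar$. By the group completion theorem \cite{MS76},
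\begin{equation}\label{eq:gc}
H_*(K(\kappa))=A(\kappa)[\epsilon^{-1}],\qquad H_*(K^\circ(\kappa))=\bigotimes_{f\mid i}\bigl(k[\xi_i]\otimes\ext[\eta_i]\bigr).
\end{equation}
In the second formula $\xi_i$ and $\eta_i$ stand for $\epsilon^{-f}\xi_i$ and $\epsilon^{-f}\eta_i$.

\begin{theorem}[\cite{Qui72}]\label{thm:Kbar}\hfill
\begin{enumerate}
\item For $i\geq1$ one has $K_{2i}(\Fbar)=0$ and $K_{2i-1}(\Fbar)\cong\bigoplus_{r\neq p}\Q_r/\Z_r$, with $F$ acting by $q^i$. The group $K_j(\F_{q^d})$ maps isomorphically onto the fixed points of $F^d$ in $K_j(\Fbar)$.
\item Brauer lifting induces an isomorphism of Hopf algebras $H_*(K^\circ(\Fbar))\cong H_*(BU)$. In particular this algebra is polynomial on classes of even degree.
\end{enumerate}
\end{theorem}

As $F^d-1$ is surjective on $K_j(\Fbar)$ for $j\geq1$, part (1) shows that the natural $F$-equivariant map to the homotopy fixed points is an equivalence:
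\begin{equation}\label{eq:descent}
\bK^\circ(\F_{q^d})\xrightarrow{\ \sim\ }\bK^\circ(\Fbar)^{hF^d}.
\end{equation}

\begin{lemma}\label{lem:indec}
For $e\mid i$, the class $\xi_i\in H_{2i}(K^\circ(\F_q))$ maps to an indecomposable element of $H_*(K^\circ(\Fbar))$.
\end{lemma}

\begin{proof}
The $i$-th power sum of the Chern roots is a primitive class in $H^{2i}(BU)$, so it vanishes on decomposables. Over $\Fbar$, the representation $C=\F_{q^e}^\times\to\GL_e(\F_q)$ is the sum of the characters $c\mapsto c^{q^a}$ for $0\leq a<e$. Let $u\in H^2(C)$ be the first Chern class of the Brauer lift of $c\mapsto c$. The power sum restricts to $\sum_a(q^au)^i=e\,u^i$. This generates $H^{2i}(C)$ because $e\mid\ell-1$, so it pairs non-trivially with $\xi_i$.
\end{proof}

\section{Gluing cohomology along cells of the building}
We first recall the spectral sequence attached to a building. We then identify it for $\GL_m(D)$, including its higher differentials, with one that involves only finite groups.

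\subsection{The spectral sequence}\label{sec:ss}
Our groupoids have discrete sets of objects and locally profinite sets of morphisms. The cochains of such a groupoid are the locally constant functions on its nerve. Its cohomology is the product, over isomorphism classes, of the cohomology of the automorphism groups. If a group $H$ acts on a set $S$ with open stabilizers, we write $S\mmod H$ for the action groupoid.

Let a locally profinite group $H$ act on a contractible CW complex $\mc B$. Assume that the stabilizer $H_\sigma$ of each cell is open and fixes the cell pointwise. Let $\mc B_s$ be the set of $s$-cells, oriented $H$-invariantly. The cochain complexes of the groupoids $\mc B_s\mmod H$ form a double complex. Its $j$-th row is the cellular cochain complex of $\mc B$ with coefficients in the locally constant functions on $H^j$. As $\mc B$ is contractible, the total complex computes $H^*(H)$, and we get
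\begin{equation}\label{eq:ss}
E_1^{s,j}=\prod_{\sigma\in H\backslash\mc B_s}H^j(H_\sigma)\ \Longrightarrow\ H^{s+j}(H).
\end{equation}
This is natural in $(H,\mc B)$. For a simplicial set one may include the degenerate simplices without changing the second and later pages. If there are finitely many orbits of cells and the stabilizers are compact, the K\"unneth formula on $E_1$ gives $P(H\times H')=P(H)P(H')$.

Now let $G$ be split, with root datum $(X,\Phi,X^\vee,\Phi^\vee)$. The group $\widetilde W=X^\vee\rtimes W$ acts on the apartment $\mc A=X^\vee\otimes\R$. Every point of the building $\mc B(G)$ is $G(E)$-conjugate to a point of $\mc A$, which is unique up to $\widetilde W$.

For $x\in\mc A$, let $W_x\subset W$ be the isomorphic image of its stabilizer in $\widetilde W$, and put $\Phi_x=\{\alpha\in\Phi:\alpha(x)\in\Z\}$. The stabilizer $G_x\subset G(E)$ has normal subgroups $G_x^+\subset G_x^\circ$ with the following properties. The group $G_x^+$ is pro-$p$. The quotient $G_x^\circ/G_x^+$ is the group of $\F_q$-points of the split group with root datum $(X,\Phi_x,X^\vee,\Phi_x^\vee)$. Finally,
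\begin{equation}\label{eq:pi0}
G_x/G_x^\circ\cong W_x/W(\Phi_x)\hookrightarrow(X^\vee/\Z\Phi^\vee)_{\mathrm{tors}}.
\end{equation}

Choose a $\widetilde W$-invariant triangulation of $\mc A$ which refines the facets and in which stabilizers of simplices fix them pointwise. For example, enlarge the set of walls to an invariant locally finite arrangement with bounded chambers, and subdivide barycentrically. The group $G_x$ is constant on each open simplex. Hence the translates of these simplices triangulate $\mc B(G)$, and \eqref{eq:ss} applies.

\subsection{Lattice chains and the cyclic bar construction}
Let $\varpi$ be a uniformizer of $D$. The residue field of $D$ is $\kappa=\F_{q^d}$. The map $a\mapsto\varpi^{-1}a\varpi$ induces a generator $\phi=F^h$ of $\Gal(\kappa/\F_q)$, where $h$ is prime to $d$.

\begin{definition}[cf.\ \cite{Wal79}]
Let $M$ be a monoid in sets, groupoids or spaces, with an automorphism $\phi$. The \emph{twisted cyclic bar construction} is the simplicial object with $B^\phi_s(M)=M^{s+1}$ and faces
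\[
d_i(x_0,\dots,x_s)=
\begin{cases}
(x_0,\dots,x_ix_{i+1},\dots,x_s),& i<s,\\
(\phi(x_s)x_0,x_1,\dots,x_{s-1}),& i=s.
\end{cases}
\]
The $i$-th degeneracy inserts the unit after $x_i$.
\end{definition}

The simplicial groupoid $B^\phi_\bullet(\mc V(\kappa))$ is the disjoint union of its parts $B^\phi_\bullet(\mc V(\kappa))_m$ of total rank $m$.

Let $V=D^m$, viewed as a right vector space. Let $\mc L_s$ be the set of chains of $\mc O_D$-lattices
\[
L_0\subseteq L_1\subseteq\dots\subseteq L_s\subseteq L_0\varpi^{-1}
\]
in $V$. Omitting and repeating lattices makes $\mc L_\bullet$ a simplicial set, whose realization is the building of $\GL_m(D)$.

We recall from \cite{Gra82} why it is contractible. The lattices in a given finite subcomplex lie between $N$ and $N\varpi^{-n}$ for some lattice $N$ and some $n$. The maps $\rho_i(L)=L+N\varpi^{-i}$ are simplicial, and the chains
\[
\rho_i(L_0)\subseteq\dots\subseteq\rho_i(L_a)\subseteq\rho_{i+1}(L_a)\subseteq\dots\subseteq\rho_{i+1}(L_s)
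\]
give a homotopy from $\rho_i$ to $\rho_{i+1}$. On the subcomplex, $\rho_0$ is the inclusion and $\rho_n$ is constant.

\begin{proposition}\label{prop:cyclic}
The spectral sequence \eqref{eq:ss} for the action of $\GL_m(D)$ on $\mc L_\bullet$ is isomorphic to the cohomology spectral sequence of the simplicial groupoid $B^\phi_\bullet(\mc V(\kappa))_m$.
\end{proposition}

\begin{proof}
We construct a simplicial groupoid $\mc S_\bullet$ which maps to both sides. An object of $\mc S_s$ is a tuple $(b_0,\dots,b_s)$ of possibly empty sequences of vectors whose concatenation is a basis of $V$. Let $P_a$ be the $\mc O_D$-span of $b_a$ and let $m_a$ be its rank. A morphism to $(b'_0,\dots,b'_s)$ is an element $g\in\GL_m(D)$ with $gP_a=P'_a$ for all $a$. Faces and degeneracies are given on objects by the formulas of the cyclic bar construction, for concatenation and the automorphism $b\mapsto b\varpi$. On morphisms they send $g$ to $g$.

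Define $\mc S_s\to\mc L_s\mmod\GL_m(D)$ by $g\mapsto g$ and
\[
L_i=P_0\oplus\dots\oplus P_i\oplus P_{i+1}\varpi\oplus\dots\oplus P_s\varpi.
\]
For $i<s$, merging $P_i$ and $P_{i+1}$ omits $L_i$. Deleting $P_s$ and replacing $P_0$ by $P_s\varpi\oplus P_0$ omits $L_s$. Inserting an empty sequence repeats a lattice. So these functors are simplicial.

Define $\mc S_s\to B^\phi_s(\mc V(\kappa))_m$ by sending an object to $(m_0,\dots,m_s)$, and $g$ to the reductions of the matrices of $g\colon P_a\to P'_a$ in the given bases. If $g$ has matrix $(g_{uv})$ in the bases $b_s$ and $b_s'$, then it has matrix $(\varpi^{-1}g_{uv}\varpi)$ in the bases $b_s\varpi$ and $b_s'\varpi$. So these functors are simplicial too.

Every lattice chain has an adapted basis. Its orbit is determined by the numbers $m_a=\dim_\kappa L_a/L_{a-1}$, where $L_{-1}=L_s\varpi$. Hence both functors are bijective on isomorphism classes. On automorphism groups they are the first arrow and the composite in
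\[
\prod_a\GL_{m_a}(\mc O_D)\longrightarrow\operatorname{Stab}(L_\bullet)\longrightarrow\prod_a\GL(L_a/L_{a-1}).
\]
The second arrow and the composite are surjective with pro-$p$ kernels. Thus both functors induce isomorphisms on cohomology for each $s$, and hence isomorphisms of spectral sequences from $E_1$ on.
\end{proof}

\subsection{Laurent polynomials}
The following is essentially contained in \cite{Fol15}. The input is Theorem C of that paper: the unipotent factor of a parabolic subgroup of a split Kac--Moody group over $\F_q$ has no homology in positive degrees with coefficients in a field of characteristic different from $p$.

\begin{proposition}\label{prop:laurent}
Let $G$ be $\GL_n$ or a split simply connected simple group, and let $E=\F_q(\!(z)\!)$. For every $\ell\neq p$, restriction from $G(E)$ to the discrete group $\Delta=G(\F_q[z,z^{-1}])$ is an isomorphism on cohomology.
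\end{proposition}

\begin{proof}
The group $\Delta$ contains $T(\F_q)$, the affine root subgroups, and representatives of $\widetilde W$. It therefore has the same orbits on $\mc B(G)$ as $G(E)$, and $\Delta\cap G_x$ surjects onto $G_x/G_x^+$ for $x\in\mc A$. The kernel $\Delta\cap G_x^+$ is the unipotent factor of a parabolic subgroup of the untwisted affine Kac--Moody group of $G$. For $\GL_n$ this kernel lies in $\SL_n$, because the only unit of $\F_q[z,z^{-1}]$ in $1+z\mc O_E$ is $1$. By Foley's theorem the kernel is acyclic. So restriction is an isomorphism on the first page of \eqref{eq:ss}.
\end{proof}

\section{Explicit computations for \texorpdfstring{$\GL_m(D)$}{GLm(D)}}
In this section we work with the homology spectral sequence $E^r$ of $B^\phi_\bullet(\mc V(\kappa))$. It is graded by rank. By Proposition \ref{prop:cyclic}, its rank $m$ part is dual to the spectral sequence for $H^*(\GL_m(D))$.

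\subsection{The second page}
For $y\in A=A(\kappa)$, the symbol $\sigma y$ denotes a class in simplicial degree $1$ with the same rank as $y$ and with total degree $\deg y+1$.

\begin{proposition}\label{prop:E2}
As a $k[\epsilon]$-module, graded by rank and total degree,
\[
E^2\cong k[\epsilon]\otimes\ext[\sigma\epsilon]\otimes\bigotimes_{e\mid i}\bigl(k[\xi_i]\otimes\ext[\eta_i,\sigma\xi_i]\otimes\Gamma[\sigma\eta_i]\bigr).
\]
The second page for $B^\phi_\bullet(K(\kappa))$ is $E^2[\epsilon^{-1}]$, and the natural map to it is the localization. In particular this map is injective.
\end{proposition}

\begin{proof}
By the K\"unneth formula $E^1_s=A^{\otimes(s+1)}$, with the Hochschild differential for the bimodule $A_\phi$ obtained by twisting one action by $\phi$. Thus $E^2=\Tor^{A\otimes A}(A_\phi,A)$. By Theorem \ref{thm:quillen} and Lemma \ref{lem:frob}, the pair $(A,\phi)$ is a tensor product of algebras on one generator $y$ with $\phi(y)=\lambda y$. The Tor is the tensor product of their contributions.

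If $y$ is polynomial, the Koszul resolution of the diagonal gives the complex
\[
k[y]\otimes\ext[\sigma y],\qquad\partial(\sigma y)=(1-\lambda)y.
\]
If $y$ is exterior, the Koszul--Tate resolution gives
\[
\ext[y]\otimes\Gamma[\sigma y],\qquad\partial\gamma_n(\sigma y)=(1-\lambda)\,y\,\gamma_{n-1}(\sigma y).
\]
In both cases the differential vanishes if $\lambda=1$, and the homology is $k$ if $\lambda\neq1$. By Lemma \ref{lem:frob}, the generators with $\lambda=1$ are $\epsilon$ and the $\xi_i,\eta_i$ with $e\mid i$. This gives the formula.

By \eqref{eq:gc}, passing to $K(\kappa)$ replaces the factor $k[\epsilon]$ of $A$ by $k[\epsilon^{\pm1}]$. That factor contributes $k[\epsilon^{\pm1}]\otimes\ext[\sigma\epsilon]$.
\end{proof}

\subsection{Delooping the \texorpdfstring{$K$}{K}-theory of \texorpdfstring{$\F_q$}{Fq}}
For a connected infinite loop space $Z$, the bar spectral sequence
\[
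\Tor^{H_*(Z)}(k,k)\Longrightarrow H_*(BZ)
\]
is a natural spectral sequence of Hopf algebras \cite{RS65,Cla65}. Locating the first differential of such a spectral sequence by means of generators and primitives is a standard technique; see \cite{AnR05} for its use in Hochschild homology.

\begin{lemma}\label{lem:bar}
The bar spectral sequence of $K^\circ(\F_q)$ degenerates. Hence $BK^\circ(\F_q)$ has Poincar\'e series $\prod_{e\mid i}(1+t^{2i+1})/(1-t^{2i})$.
\end{lemma}

\begin{proof}
By \eqref{eq:gc}, the second page is the Hopf algebra $\bigotimes_{e\mid i}(\ext[\sigma\xi_i]\otimes\Gamma[\sigma\eta_i])$. It is generated by the $\sigma\xi_i$ and the $\gamma_{\ell^n}(\sigma\eta_i)$ for $n\geq0$. Its primitives are spanned by the $\sigma\xi_i$, of total degree $2i+1$, and the $\sigma\eta_i$, of total degree $2i$.

Suppose that $d^r$, with $r\geq2$, is the first non-zero differential. Let $y$ be one of the listed generators, of least total degree with $d^ry\neq0$. Since $d^r$ is a derivation, it vanishes in lower degrees. Since it is also a coderivation, $d^ry$ is primitive. The classes $\sigma\xi_i$ lie in filtration $1$ and support no differential, so $y$ has even degree. Hence $d^ry$ is a non-zero multiple of some $\sigma\xi_i$.

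Now map to the bar spectral sequence of $K^\circ(\Fbar)$. By Theorem \ref{thm:Kbar}(2), its second page is generated by classes of filtration $1$, so it degenerates. Therefore $d^ry$ maps to zero. But $\Tor_1$ is the module of indecomposables, so $\sigma\xi_i$ has non-zero image by Lemma \ref{lem:indec}. This is a contradiction.
\end{proof}

\subsection{Degeneration}
Let $Y$ be the geometric realization of $B^\phi_\bullet(K(\kappa))$. The next lemma shows that its homotopy type does not depend on $D$. It should be compared with the theorem of Suslin--Yufryakov \cite{SY86} on the $K$-groups of $D$.

\begin{lemma}\label{lem:Y}
The components of $Y$ are indexed by the total rank $m\in\Z$. Each of them is homotopy equivalent to $S^1\times K^\circ(\F_q)\times BK^\circ(\F_q)$.
\end{lemma}

\begin{proof}
The simplicial space $B^\phi_\bullet(K(\kappa))$ is obtained by applying $\Omega^\infty$ to the simplicial spectrum with terms $\bK(\kappa)^{\oplus(s+1)}$ and the same formulas for the faces, written additively. For $s\geq2$ every summand is degenerate. The normalized terms are therefore $\bK(\kappa)$ for $s=0,1$ and zero otherwise, with attaching map $d_0-d_1=1-\phi$. On connective spectra $\Omega^\infty$ commutes with geometric realization \cite[Proposition 1.4.3.9]{Lur17}. Hence
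\[
Y\simeq\Omega^\infty\cofib\bigl(1-\phi\colon\bK(\kappa)\to\bK(\kappa)\bigr).
\]

Let $\mathbf C$ be the cofibre of $1-\phi$ on $\bK^\circ(\kappa)$. As $\phi$ acts trivially on $K_0(\kappa)=\Z$, there is a fibre sequence of infinite loop spaces
\[
\Omega^\infty\mathbf C\longrightarrow Y\longrightarrow\Z\times S^1.
\]
Since $\pi_j\mathbf C=0$ for $j\leq0$, the second map is bijective on $\pi_0$ and surjective on $\pi_1$. So it has a section over $S^1$. Multiplying by this section identifies the identity component of $Y$ with $S^1\times\Omega^\infty\mathbf C$. All components are equivalent because $Y$ is group-like.

It remains to identify $\mathbf C$. The cofibre of $1-\phi$ is the suspension of the homotopy fixed points of $\phi$. By \eqref{eq:descent},
\[
\mathbf C\simeq\Sigma\,\bK^\circ(\Fbar)^{h\Z^2},
\]
where $\Z^2$ acts through the homomorphism $(d,h)\colon\Z^2\to\Z=\langle F\rangle$. Since $d$ and $h$ are coprime, an automorphism of $\Z^2$ turns this homomorphism into $(1,0)$. Applying \eqref{eq:descent} again, $\mathbf C$ is the cofibre of the zero endomorphism of $\bK^\circ(\F_q)$. That is, $\mathbf C\simeq\bK^\circ(\F_q)\oplus\Sigma\bK^\circ(\F_q)$.
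\end{proof}

\begin{theorem}\label{thm:GL}
For every $\ell\neq p$ and every $m$, the spectral sequence \eqref{eq:ss} for the action of $\GL_m(D)$ on $\mc L_\bullet$ degenerates, and
\[
\sum_{m\geq 0}P(\GL_m(D))\,x^m=\frac{1+tx}{1-x}\,\prod_{e\mid i}\frac{(1+t^{2i-1}x^f)(1+t^{2i+1}x^f)}{(1-t^{2i}x^f)^2}.
\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:E2}, the part of $E^2[\epsilon^{-1}]$ of any given rank has Poincar\'e series
\[
(1+t)\cdot\prod_{e\mid i}\frac{1+t^{2i-1}}{1-t^{2i}}\cdot\prod_{e\mid i}\frac{1+t^{2i+1}}{1-t^{2i}}.
\]
By \eqref{eq:gc} and Lemma \ref{lem:bar}, the three factors are the Poincar\'e series of $S^1$, $K^\circ(\F_q)$ and $BK^\circ(\F_q)$. By Lemma \ref{lem:Y}, their product is the Poincar\'e series of the abutment. So the spectral sequence of $B^\phi_\bullet(K(\kappa))$ degenerates.

The spectral sequence $E^r$ maps to it, injectively on the second page. By induction on $r$, it degenerates as well. The formula now follows from Propositions \ref{prop:cyclic} and \ref{prop:E2}.
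\end{proof}

\begin{corollary}\label{cor:stability}
Let $m\geq 2$. The restriction $H^j(\GL_m(D))\to H^j(\GL_{m-1}(D))$ is surjective for all $j$. It first fails to be injective in degree $2ea$ if $m=af+1$, and in degree $2ea-1$ if $m=af$ and $f>1$. For all other $m$ it is an isomorphism in every degree.
\end{corollary}

\begin{proof}
The inclusion of groups is compatible with the simplicial map $(L_i)\mapsto(L_i\oplus\mc O_D)$. On $E^1$ this map multiplies the zeroth tensor factor by $\epsilon$. On $E^2=E^\infty$ it is therefore multiplication by $\epsilon$, which is injective. Dually, restriction is surjective.

The Poincar\'e series of the kernel is then the coefficient of $x^m$ in $(1-x)$ times the series of Theorem \ref{thm:GL}. The infinite product is a series in $x^f$. For $a\geq1$, its coefficient of $x^{af}$ starts in degree $2ea-1$. The remaining factor is $1+tx$, and the claim follows.
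\end{proof}

\begin{example}\label{ex:e1}
Suppose that $\ell\mid q-1$, so that $e=f=1$. The series of Theorem \ref{thm:GL} is then that of the free graded-commutative $\Q$-algebra on a graded vector space $U$ of rank $1$ with Poincar\'e series $1+2t+2t^2+\dots=(1+t)^2/(1-t^2)$. We may take for $U$ the tensor product of an exterior algebra on two classes of degree $1$ and a polynomial algebra on one class of degree $2$. The rank $m$ part is $(U^{\otimes m})^{S_m}$, so Molien's formula gives
\[
P(\GL_m(D))=\frac1{m!}\sum_{w\in S_m}\frac{\det(1+tw\mid\Z^m)^2}{\det(1-t^2w\mid\Z^m)}.
\]
For instance, when $p$ is odd the mod $2$ Poincar\'e series of $\GL_2(\Q_p)$ is
\[
\frac{1+t}{1-t}\cdot\frac{1+t^2+2t^3}{1-t^4}=1+2t+3t^2+6t^3+9t^4+\cdots.
\]
At the other extreme, for $n<e$ the theorem recovers the banal answer $P(\GL_n(E))=1+t$.
\end{example}

\section{Explicit computations for split groups}
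Throughout this section $G$ is split and connected, and $\ell$ is an odd prime which divides $q-1$ and is pretty good for $G$. We keep the notation of \S\ref{sec:ss}.

\subsection{The first page in terms of the Weyl group}
For $R\in\{\Z_\ell,\Q_\ell,k\}$ put
\[
\Omega_R=\ext^*(X\otimes R)\otimes\Sym^*(X\otimes R),
\]
with exterior generators in degree $1$ and polynomial generators in degree $2$. Pulling back the standard generators of $H^1(\F_q^\times)$ and $H^2(\F_q^\times)$ along characters gives a $W$-equivariant isomorphism $\Omega_k\cong H^*(T(\F_q))=H^*(T(\mc O_E))$.

Let $T_c=\mc A/X^\vee$, a compact torus. For a subgroup $W'\subset W$ define the complex
\[
C(W',R)=\Hom_{X^\vee\rtimes W'}\bigl(C_*(\mc A,\Z),\Omega_R\bigr)=\bigl(C^*(T_c,\Z)\otimes\Omega_R\bigr)^{W'}.
\]
It computes the Bredon cohomology of $\mc A$ with coefficients in the fixed points of $\Omega_R$. Its cohomology therefore does not depend on the choice of equivariant cell structure.

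\begin{lemma}\label{lem:E1}
Restriction to $\mc A$ and to $T(\mc O_E)$ identifies the first page of \eqref{eq:ss} for $G(E)$ with the complex $C(W,k)$.
\end{lemma}

\begin{proof}
An element of $E_1^{s,*}$ is a $G(E)$-equivariant family of classes $c_\sigma\in H^*(G_\sigma)$, indexed by the oriented $s$-cells of $\mc B(G)$. Keeping the cells of $\mc A$ and restricting to $T(\mc O_E)$ defines a map of complexes to $C(W,k)$. Orbits of cells on the two sides correspond. So it suffices to show that $H^*(G_x)\to\Omega_k^{W_x}$ is an isomorphism for $x\in\mc A$.

The prime $\ell$ is pretty good for the root datum with roots $\Phi_x$. Hence $H^*(G_x^\circ)\cong\Omega_k^{W(\Phi_x)}$ by Lemma \ref{lem:finite}. The group in \eqref{eq:pi0} has order prime to $\ell$, so taking its invariants gives the claim.
\end{proof}

Let $P_2(G)$ be the Poincar\'e series of the cohomology of $C(W,k)$ for the total degree. This is the series of the second page. Let $P_0(G)$ be the corresponding series for $C(W,\Q_\ell)$. The cohomology of the latter complex is $(\ext^*X\otimes\Omega_{\Q_\ell})^W$, so
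\[
P_0(G)=\frac{1}{|W|}\sum_{w\in W}\frac{\det(1+tw\mid X)^2}{\det(1-t^2w\mid X)}.
\]

\subsection{Reduction to general linear groups}
Let $M\supset T$ be the Levi subgroup of Lemma \ref{lem:levi}. Thus $[W:W_M]$ is prime to $\ell$, and $M\times S\cong\prod_a\GL_{n_a}\times S'$ for split tori $S$ and $S'$. We use the same triangulation of $\mc A$ for $M$ as for $G$.

\begin{lemma}\label{lem:M}\hfill
\begin{enumerate}
\item The spectral sequence \eqref{eq:ss} for $M(E)$ degenerates.
\item The map $C(W_M,\Z_\ell)\otimes k\to C(W_M,k)$ is an isomorphism.
\item The cohomology of $C(W_M,\Z_\ell)$ is torsion-free.
\end{enumerate}
\end{lemma}

\begin{proof}
The three series $P(G(E))$, $P_2(G)$ and $P_0(G)$ are multiplicative in products of groups; for $P_2$, use the product cell structure. They coincide for $\GL_n$ by Theorem \ref{thm:GL} and Example \ref{ex:e1}. So they coincide for split tori and for $M\times S$, and hence for $M$. The equality $P(M(E))=P_2(M)$ is (1).

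For (2) we must show that the invariants of $\Omega_{\Z_\ell}$ under a subgroup of $W_M$ commute with reduction modulo $\ell$. We may replace $M$ by $M\times S$, since the module $\Omega$ for $M$ is an equivariant direct summand of the one for $M\times S$. Then $W_M$ permutes a basis of $X$, and so permutes the monomial basis of $\Omega$ up to sign. As $\ell$ is odd, over both $\Z_\ell$ and $k$ the invariants have as a basis the signed orbit sums of those monomials which no element of the subgroup sends to their negatives.

In each total degree, $C(W_M,\Z_\ell)$ is a finitely generated free $\Z_\ell$-module. By (2) and the equality $P_2(M)=P_0(M)$, its cohomology has the same dimensions modulo $\ell$ as it has rationally. The universal coefficient theorem gives (3).
\end{proof}

\begin{theorem}\label{thm:split}
The statements of Lemma \ref{lem:M} hold for $G$ and $W$ in place of $M$ and $W_M$. Consequently
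\[
P(G(E))=\frac{1}{|W|}\sum_{w\in W}\frac{\det(1+tw\mid X)^2}{\det(1-t^2w\mid X)}.
\]
\end{theorem}

\begin{proof}
The inclusion $C(W,R)\subset C(W_M,R)$ has the retraction
\[
c\longmapsto\frac1{[W:W_M]}\sum_{w\in W/W_M}w\cdot c,
\]
which is a map of complexes and is compatible with change of $R$. Statements (2) and (3) pass to this direct summand. Together they give $P_2(G)=P_0(G)$.

The $M(E)$-equivariant inclusion $\mc B(M)=M(E)\cdot\mc A\subset\mc B(G)$ induces a map from the spectral sequence of $G(E)$ to that of $M(E)$. Under Lemma \ref{lem:E1}, it is the inclusion $C(W,k)\subset C(W_M,k)$ on the first page. This inclusion is split, so the map is injective on the second page. The target degenerates, hence so does the source. This is (1), and it gives $P(G(E))=P_2(G)$.
\end{proof}

\subsection{Classes not detected on the torus}
\begin{corollary}\label{cor:detection}
If $\ell\nmid|W|$, restriction is an isomorphism $H^*(G(E))\cong H^*(T(E))^W$. If $\ell$ divides $|W|$, restriction to $T(E)$ has a non-zero kernel in degree $2\dim T$.
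\end{corollary}

\begin{proof}
The spectral sequences of $G(E)$ and $T(E)$ both degenerate, and restriction is the inclusion $C(W,k)\subset C(1,k)$ on the first page. If $\ell\nmid|W|$, taking $W$-invariants is exact, and the first claim follows.

Suppose that $\ell$ divides $|W|$, and let $r=\dim T$. Orient $\mc A$ and choose a generator $\omega$ of the $W$-stable summand $\ext^rX\otimes\Z_\ell$ of $\Omega_{\Z_\ell}$. The group $\widetilde W$ acts on $\omega$ and on the orientation by the same character, and it permutes the $r$-simplices freely. So there is a cocycle $c\in C(W,\Z_\ell)$ with value $\omega$ on the positively oriented $r$-simplices of one orbit and value $0$ on the other orbits.

For an $r$-cochain $c'\in C(W,\Z_\ell)$, let $I(c')\in\Z_\ell$ be the sum of the coefficients of $\omega$ in $c'(\sigma)$, as $\sigma$ runs over positively oriented representatives of the orbits. Then $|W|\,I(c')$ is the coefficient of $\omega$ in the value of $c'$ on the fundamental cycle of $T_c$. Hence $I$ vanishes on coboundaries. Since $I(c)=1$ and $C(W,k)=C(W,\Z_\ell)\otimes k$, the reduction of $c$ is non-zero in $E_2^{r,r}=E_\infty^{r,r}$. Its image in $H^r(T_c)\otimes\Omega_k$ is $|W|\,\omega=0$.

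Both buildings have dimension $r$. So for both groups $E_\infty^{r,r}$ is the last step of the filtration, and is a subspace of $H^{2r}$. We have therefore found a non-zero class in $H^{2r}(G(E))$ which restricts to zero.
\end{proof}

\appendix
\section{Pretty good primes}
The two lemmas below are probably known to experts. The first is close to the description of standard groups in \cite{Her13}, and the second extends Remark \ref{rem:quillen}. We include proofs of the exact statements that we use.

\subsection{A Levi subgroup of type \texorpdfstring{$A$}{A}}
\begin{definition}[\cite{Her13}]\label{def:pg}
A prime $\ell$ is \emph{pretty good} for the root datum $(X,\Phi,X^\vee,\Phi^\vee)$ if $X/\Z\Psi$ and $X^\vee/\Z\Psi^\vee$ have no $\ell$-torsion for every subset $\Psi\subset\Phi$.
\end{definition}

The condition is clearly inherited by subsystems of $\Phi$. By \cite[\S2]{Her13}, very good primes are pretty good, and pretty good primes are good. Recall that the bad primes are $2$ in types $B$, $C$ and $D$, the primes $2$ and $3$ in the exceptional types, and also $5$ in type $E_8$.

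\begin{lemma}\label{lem:levi}
Let $G$ be a split connected reductive group over a field, and let $\ell$ be pretty good for $G$. There is a standard Levi subgroup $M$ such that $[W:W_M]$ is prime to $\ell$ and
\[
M\times S\cong\prod_a\GL_{n_a}\times S'
\]
for some split tori $S$ and $S'$, compatibly with the maximal tori.
\end{lemma}

\begin{proof}
Each irreducible component of $\Phi$ has a parabolic subsystem of type $A$ whose Weyl group has index divisible only by bad primes. In types $B_n$, $C_n$ and $D_n$ take $A_{n-1}$, of index a power of $2$. In types $E_6$, $E_7$ and $E_8$ take $A_5$, $A_6$ and $A_7$, of index $72$, $576$ and $17280$. In types $F_4$ and $G_2$ take the empty subsystem. Moreover, the base $\ell$ expansion of $n$ gives a Young subgroup of $S_n$ of index prime to $\ell$ whose blocks have $\ell$-power size. We obtain a standard Levi subgroup $M$ of type $\prod_aA_{n_a-1}$, with every $n_a$ a power of $\ell$ and with $[W:W_M]$ prime to $\ell$.

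Let $Q\subset P$ be the coroot and coweight lattices of $\Phi_M$. The torsion subgroups of $X/\Z\Phi_M$ and $X^\vee/Q$ embed in $\prod_a\Z/n_a$, which is an $\ell$-group. They have no $\ell$-torsion, so they vanish. The root datum of $M$ is thus given by a factorization
\[
Q\longrightarrow X^\vee\xrightarrow{\ \pi\ }P
\]
of the inclusion $\iota\colon Q\to P$, in which the first map is split injective and $\pi$ is surjective. Write $X^\vee=Q\oplus N$ and $\pi=(\iota,\nu)$. The root datum of $\prod_a\GL_{n_a}$ has the same form, with a lattice $N'$ and a map $\nu'\colon N'\to P$.

Since $\pi$ is surjective, $\nu'$ lifts to a map $N'\to X^\vee$. The resulting shear of $X^\vee\oplus N'$ is the identity on $Q$, and identifies the two maps
\[
(\iota,\nu,0),\ (\iota,\nu,\nu')\colon Q\oplus N\oplus N'\longrightarrow P.
\]
By symmetry, $(\iota,\nu,\nu')$ is identified with $(\iota,0,\nu')$ in the same way. Let $S$ and $S'$ be the split tori with cocharacter lattices $N'$ and $N$. We have shown that $M\times S$ and $\prod_a\GL_{n_a}\times S'$ have isomorphic root data, so they are isomorphic.
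\end{proof}

\subsection{Finite reductive groups}
\begin{lemma}\label{lem:finite}
Let $G$ be a split connected reductive group over $\F_q$. Let $\ell$ be an odd prime which divides $q-1$ and is pretty good for $G$. Then restriction is an isomorphism $H^*(G(\F_q))\cong H^*(T(\F_q))^W$.
\end{lemma}

\begin{proof}
We use the same letter for a group and for its $\F_q$-points. The statement holds for $\GL_n$ by Remark \ref{rem:quillen}. By the K\"unneth formula it holds for the Levi subgroup $M$ of Lemma \ref{lem:levi}.

Let $B\subset P$ be the standard Borel subgroup and the standard parabolic subgroup with Levi factor $M$. Then $H^*(P)=H^*(M)=H^*(T)^{W_M}$. By the Bruhat decomposition, $[G:P]$ is a sum of $[W:W_M]$ powers of $q$, so it is prime to $\ell$. Hence $H^*(G)$ injects into $H^*(P)$, and therefore into $H^*(T)^W$.

Conversely, let $y\in H^*(T)^W$, and let $\tilde y\in H^*(P)$ restrict to $y$. The double coset formula gives
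\[
\res^G_B\tr_P^G\tilde y=\sum_{w\in W/W_M}\tr^B_{B\cap wPw^{-1}}\bigl({}^w\tilde y|_{B\cap wPw^{-1}}\bigr).
\]
Both $B$ and $B\cap wPw^{-1}$ are semidirect products of $T$ with a $p$-group, so restriction identifies their cohomology with $H^*(T)$. Under this identification each transfer is multiplication by the index, which is a power of $q$ and so equals $1$ in $k$. The sum is therefore $[W:W_M]\,y$, and $y$ lies in the image of $H^*(G)$.
\end{proof}

\end{document}
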